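\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Convex billiards with polynomial integrals\\ of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a surface of constant curvature, a smooth strictly convex billiard with a non-constant polynomial first integral has one of degree at most two. We show that in variable curvature every degree occurs. For each $n\ge 3$ we construct a real-analytic deformation of the Euclidean disc whose billiard has an integral of degree $n$ generating all its polynomial integrals. We also construct smooth, almost flat tables whose wall reflects a hexagonal geodesic 3-web into itself. They have a cubic integral and a stable orbit of period three.
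\end{abstract}

\section{Introduction}

A thin glass plate with a smooth convex silvered rim traps light: a ray launched inside goes on reflecting forever. An optician who wants the rays to obey a conservation law has little choice as long as the glass is homogeneous. Round and elliptic plates will do, and their laws are linear or quadratic in the direction of the ray. Do more complicated laws appear if the refractive index is allowed to vary slightly from point to point?

Geometrically, the index defines a Riemannian metric on a disc, and the rays are billiard trajectories. We ask for a function on unit tangent vectors that is polynomial in the velocity, constant along geodesics and invariant under reflection in the wall. The problem is to find the values that the least degree of such an integral can take.

The conjecture that ellipses are the only integrable convex tables in the plane is attributed to Birkhoff and was recorded by Poritsky \cite{Po-50}. Kaloshin and Sorrentino \cite{KS-18} proved a version of it near ellipses, and a proof for smooth tables with a collar of caustics appeared in the recent preprint \cite{OA-26}. Its algebraic form is due to Bolotin \cite{Bo-90,Bo-92}: on a surface of constant curvature, a smooth convex table with a non-constant polynomial integral is bounded by a conic, so that the least degree is 1 or 2. This was established by Bialy and Mironov \cite{BM-17a,BM-17b} and Glutsyuk \cite{Gl-21}.

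In variable curvature, the role of conics is played by the coordinate lines of Liouville metrics $(U_1(x)+U_2(y))(dx^2+dy^2)$. The corresponding tables have quadratic integrals; see Popov and Topalov \cite{PT-03} and Agafonov \cite{Ag-21}. Glutsyuk, Izmestiev and Tabachnikov \cite{GIT-21} conjectured that a strictly convex wall with a collar of caustics is always such a coordinate line. The algebraic counterpart of their conjecture is Bolotin's statement for arbitrary metrics: the least degree should not exceed two. Geodesic flows with integrals of high degree do exist \cite{Te-97,Ki-01}, but a strictly convex wall is a severe additional constraint. We know of no earlier example satisfying it with least degree above two.

In this paper we solve the degree problem. For every $n\ge3$ we deform the Euclidean disc, real-analytically, so that the billiard has an integral of degree $n$ and every polynomial integral is a polynomial in it (Theorem \ref{analytic}). Thus the theorem of Bialy, Mironov and Glutsyuk fails in every degree under arbitrarily small analytic changes of the metric. The phase cylinders of these tables are foliated by invariant circles. We then construct smooth tables of a different kind, $C^2$-close to the Euclidean disc, with a cubic integral and a chain of three islands (Theorem \ref{smooth}).

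Agafonov \cite{Ag-19} studied an integral through the geodesic web of its zero directions. He proved that cubic integrals with three distinct real roots correspond to hexagonal geodesic 3-webs, and, in the superintegrable case, described these webs by curves in the dual space, i.e.\ the space of geodesics. In the plane this description is the theorem of Graf and Sauer \cite{GS-24}: the dual curve is a cubic. Our integrals likewise vanish on a dual cubic, and Agafonov's correspondence gives the hexagonal web in Theorem \ref{smooth}. The metric is recovered from holomorphic discs in the complexified dual space, by a planar version of the construction of LeBrun and Mason \cite{LM-02}. The main new point is that, in these terms, the existence of a wall becomes a {\it linear} integral equation in one variable. This linearity is akin to Tsarev's generalized hodograph method \cite{Ts-85}, which applies to the equations for such metrics \cite{BM-11,Ag-19}.

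\section{Billiard integrals and their wall polynomials}

By a {\it table} we mean a compact surface with a smooth metric whose boundary, the {\it wall}, is connected and has geodesic curvature $k_g>0$. Let $s$ be the arc length on the wall, and let $\phi$ be the angle between a unit vector and the wall.

\begin{definition}
A polynomial integral of the billiard is a smooth function $I$ on unit tangent vectors that is polynomial in the velocity, constant along geodesics, and even in $\phi$ over the wall. Over the wall we then have $I=Q_s(p)$, where $p=\cos\phi$ and $Q_s$ is a polynomial. We call $Q_s$ the wall polynomial of $I$.
\end{definition}

\begin{lemma}\label{minimal}
Suppose that the wall polynomials of $I$ have degree $n$ and that\\
a) $Q_s(1)$ is constant and $Q_s'(1)>0$,\\
b) each $Q_s$ has a simple zero,\\
c) no non-zero complex number is a critical value of $Q_s$ for all $s$ in an arc.\\
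Then any polynomial integral $J$, defined near an arc of the wall, coincides over this arc with a polynomial in $I$. If $J$ is defined on the whole table and all geodesics meet the wall, then $J$ is a polynomial in $I$ everywhere.
\end{lemma}
{\it Proof:} Put $y=Q_s(1)-I$. By a), $y$ is of exact order $\phi^2$, and near $p=1$ the wall polynomial $\tilde Q_s$ of $J$ has a convergent expansion $\sum h_j(s)y^j$. The billiard map sends $(s,\phi)$ to $(s+2\phi/k_g+O(\phi^2),\,\phi+O(\phi^2))$. If $h_0,\dots,h_{j-1}$ are constant, this map preserves
$$
y^{-j}\Big(J-\sum_{i<j}h_iy^i\Big)=h_j(s)+O(\phi^2),
$$
whence $h_j'=0$. By induction, $\tilde Q_s=h\circ Q_s$ near $p=1$, where the germ $h$ does not depend on $s$.

The function $h$ is algebraic, and its finite branch points are critical values of every $Q_s$. By c), it can branch only over $0$ and $\infty$. Its Riemann surface is therefore the covering $v\mapsto v^d$ for some $d$. Since $Q_s$ factors through this covering, it is a $d$-th power, and b) gives $d=1$. Thus $h$ is rational. It has no finite poles, because $\tilde Q_s$ has none. The last claim follows by propagation along geodesics.
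\hfill $\Box$

\begin{corollary}\label{caustics}
Under the hypotheses of Lemma \ref{minimal} with $n\ge3$, a neighbourhood of the wall is foliated by caustics, but no arc of the wall is a coordinate line of a Liouville metric.
\end{corollary}
{\it Proof:} Let $r$ be the distance from the wall. Over the wall the geodesic field is $X=\cos\phi\,\partial_s+\sin\phi\,\partial_r-k_g\cos\phi\,\partial_\phi$. Differentiating $XI=0$ in $\phi$ at $\phi=0$, we get $I_r=k_gI_{\phi\phi}=-k_gQ_s'(1)<0$.

Hence the non-degenerate local maximum of $I$ near $\phi=0$ defines a smooth function $R$ near the wall. It is constant on the wall and decreases inwards. (This is a Riemann invariant of \cite{BM-11}.) Since $I_\phi=0$ at the maximum, the equation $XI=0$ shows that the level curves of $R$ are tangent to the maximizing directions. A short, positively oriented chord touches the level curve on which $R$ is smallest along it, and at the point of contact $I=R$. So such a chord touches the curve $R=c$ if and only if $I=c$ on it, and these curves are caustics.

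A coordinate line of a Liouville metric would give the integral $U_2\cos^2\phi-U_1\sin^2\phi$. Its wall polynomial has degree two, contrary to Lemma \ref{minimal}.
\hfill $\Box$

\section{Metrics from the dual space}

The oriented line $x\cos\psi+y\sin\psi=L$ has coordinates $(\psi,L)$, and reversal of orientation is $\iota(\psi,L)=(\psi+\pi,-L)$. Let $Z=(\mathbb C/2\pi\mathbb Z)\times\mathbb C$ be the complexified dual space, and let $N\subset Z$ consist of the real points with $|L|<3$. We write $\zeta=e^{i\phi}$.

\begin{definition}
A disc is a loop $D(\phi)=(\phi+\chi,L)$ in $Z$ such that $\chi$ and $\zeta L$ extend to even holomorphic functions of $\zeta$ in $|\zeta|<1$. Its parameters are
$$
a=\Re\chi|_{\zeta=0},\qquad c=2\,\zeta L|_{\zeta=0}.
$$
The disc is attached to a map $E:N\to Z$ if $D=E\circ C$ for a real loop $C=(\phi+u,v)$, where $u(\phi+\pi)=u(\phi)$ and $v(\phi+\pi)=-v(\phi)$.
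\end{definition}
Replacing $D(\phi)$ by $D(\phi+\phi_0)$ changes the parameters to $(a+\phi_0,ce^{-i\phi_0})$. We call $z=ce^{ia}$ the {\it point} of the disc. The discs attached to the inclusion $N\subset Z$ are the pencils of lines, and $z$ is the vertex of the pencil.

\begin{lemma}\label{discs}
Let $E_\epsilon:N\to Z$ be a smooth finite-dimensional family of maps commuting with $\iota$. Suppose that $E_0(\psi,L)=(\psi+i\nu(L),L)$, where $\nu$ is real and even. For $|c|\le2$ there is exactly one disc with parameters $(a,c)$ attached to $E_0$; it is given by
\begin{equation}\label{base}
L=\Re(c\zeta^{-1}),\qquad \Im\chi=\nu(L)\quad \text{on }|\zeta|=1 .
\end{equation}
For small $\epsilon$ there is a unique disc with these parameters, attached to $E_\epsilon$, whose real loop is close to that of (\ref{base}) in the Sobolev space $H^1(S^1)$. This loop is jointly smooth in $(\phi,a,c,\epsilon)$, and real-analytic if the family $E_\epsilon$ is.
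\end{lemma}
{\it Proof:} For $h=\sum h_j\zeta^j$ put $\mathcal Ph=\Re h_0+2\Re\sum_{j<0}h_j\zeta^j$. This operator is bounded on $H^1$ and fixes real functions. Writing $E_\epsilon\circ C=(\phi+\chi,L)$, we have to solve
$$
\mathcal P\chi=a,\qquad \mathcal PL=\Re(c\zeta^{-1})
$$
for $(u,v)$. As $H^1(S^1)$ is a Banach algebra of continuous functions, the left-hand sides are smooth (respectively, analytic) in $(u,v,\epsilon)$. For $\epsilon=0$ they equal $(u+\mathcal P(i\nu(v)),v)$, and this map is a diffeomorphism onto its image. The implicit function theorem, applied along the compact set of solutions (\ref{base}), gives a unique $C_{a,c,\epsilon}\in H^1$ with the required dependence on the parameters. By uniqueness,
$$
C_{a,c,\epsilon}(\phi)=C_{a+\phi,\,ce^{-i\phi},\,\epsilon}(0).
$$
Evaluation at $0$ is a bounded linear map on $H^1$, so the regularity is joint.
\hfill $\Box$

\medskip
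Fix $E=E_\epsilon$. Let $D_z$ be the disc with parameters $(0,z)$, and put $\mu(z)=\Im\chi|_{\zeta=0}$. Consider a form
\begin{equation}\label{omega}
\omega=\Omega(\psi)\,dL\wedge d\psi,\qquad \Omega=1+\sum_{j\ge1}h_je^{2ij\psi},
\end{equation}
where the series converges in a half-plane $\Im\psi>\mathrm{const}$ containing all the loops $D_z$. The next lemma adapts the argument of \cite{LM-02}.

\begin{lemma}\label{metric}
Suppose that $E^*\omega$ is real and that the real and imaginary parts of $\varpi=dz-z\,d\mu$ are independent. Identify $(z,\phi)$ with the unit vector $w$ of the metric
\begin{equation}\label{g}
g=|\varpi|^2=e^{2\mu}\,|d(ze^{-\mu})|^2
\end{equation}
for which $\varpi(w)=ie^{i\phi}$. Let $F$ be a homogeneous polynomial of degree $n$ in $L,\cos\psi,\sin\psi$ that is real on $E(N)$. Then $I(z,\phi)=F(D_z(\phi))$ is a first integral of the geodesic flow of $g$, homogeneous of degree $n$ in the velocity.
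\end{lemma}
{\it Proof:} The pull-back of $\omega$ to the space of pairs $(z,\phi)$ is real. It equals $d\phi\wedge\beta+\beta'$, where
$$
\beta=\Omega\,(L_\phi\, d_z\psi-\psi_\phi\, d_zL),\qquad \beta'=\Omega\, d_zL\wedge d_z\psi .
$$
By the maximum principle, $\Omega$ is holomorphic on each disc; it is even and equals $1$ at $\zeta=0$. So the Fourier series of $\beta$ contains only odd powers $\zeta^j$ with $j\ge-1$. The coefficient of $\zeta^{-1}$ is
$$
(-iz/2)(i\,d\mu)-dz/2=-\varpi/2 .
$$
Since $\beta$ is real, $\beta=-\Re(\zeta^{-1}\varpi)$.

Thus $\beta=\partial_\phi\alpha$, where $\alpha=\Re(-i\zeta^{-1}\varpi)$ is the Liouville form of $g$. The form $\omega-d\alpha$ is closed and has no $d\phi$ term, so it does not depend on $\phi$. It also changes sign under $\phi\mapsto\phi+\pi$, hence it vanishes.

The geodesic field spans the kernel of $d\alpha=\Omega\,dL\wedge d\psi\ne0$. Therefore it annihilates $L$, $\psi$ and $I$. Finally, $I$ is real, and its Fourier series contains only powers $\zeta^j$ with $j\ge-n$ and $j\equiv n \pmod 2$. So it is a form of degree $n$ in $\cos\phi,\sin\phi$.
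\hfill $\Box$

\begin{lemma}\label{wall}
In the setting of Lemma \ref{metric}, let $D^\theta$, $\theta\in S^1$, be a smooth family of discs from Lemma \ref{discs} whose points $z(\theta)$ trace an embedded strictly convex curve. Suppose that $F(D^\theta(\phi))=Q_\theta(\cos\phi)$, that $Q_\theta(1)$ is constant, and that $dI\ne0$ at $(z(\theta),a(\theta))$. Then $I$ is an integral of the billiard inside this curve, with wall polynomials $Q_\theta$.
\end{lemma}
{\it Proof:} We have $I(z(\theta),a(\theta)+\phi)=Q_\theta(\cos\phi)$, so we need only check that the direction $a(\theta)$ is tangent to the curve. At $(z(\theta),a(\theta))$ the kernel of $dI$ is spanned by $\partial_\phi$ and the geodesic field. It also contains the velocity of $\theta\mapsto(z(\theta),a(\theta))$, because $Q_\theta(1)$ is constant. Projecting to the surface gives the claim.
\hfill $\Box$

\section{Analytic tables with integrals of arbitrary degree}

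\begin{theorem}\label{analytic}
For every $n\ge3$ there is a family of metrics $g_\delta$ on the closed unit disc, real-analytic jointly in the point and in $\delta$, such that $g_0$ is Euclidean and, for small $\delta\ne0$:\\
1) the billiard has a homogeneous integral $I$ of degree $n$;\\
2) every polynomial integral of the billiard is a polynomial in $I$, so that none of degree less than $n$ is non-constant;\\
3) the phase cylinder is foliated by invariant circles.
\end{theorem}

The proof occupies this section. Put $m=n-2$ and
$$
F=L^m\big(L^2+V(\psi)\big),\qquad V(\psi)=1+2\delta\cos2\psi .
$$
Since $\cos^2\psi+\sin^2\psi=1$, this is a form of degree $n$ in $L,\cos\psi,\sin\psi$. The curve $F=0$ is a reducible Graf--Sauer cubic: a pencil of lines, counted $m$ times, and an imaginary conic. We keep $F$ fixed. The unknowns are a real number $\gamma$ and the function $\Omega$ in (\ref{omega}), which we take with
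\begin{equation}\label{norm}
h_j\in\mathbb R,\qquad \sum|h_j|e^{4j}\ \text{ small}.
\end{equation}
The number $\gamma$ will be close to the root $\gamma_0\in(0,1)$ of $\sinh^2\gamma_0=m/n$.

\subsection{Level curves and the real structure}

Let $\Lambda(y;V_0,V)$ be the root near $1$ of
$$
\Lambda^m(y\Lambda^2+V)=y+V_0,\qquad\text{and put}\qquad
K(y;V_0,V)=\frac1{\Lambda^{m-1}(ny\Lambda^2+mV)} .
$$
The implicit function theorem gives two facts.

(i) The functions $\Lambda$ and $(ny+m)K$ are holomorphic when $y$ ranges over a compact subset of $\mathbb{CP}^1\setminus\{-m/n\}$ and $V_0,V$ are close to $1$. They are real for real arguments, and equal $1$ for $V_0=V=1$.

(ii) The functions $\Lambda$ and $yK$ depend only on $V_0/y$ and $V/y$, and are holomorphic when these two ratios are small.

The level curve of $F$ through $(\psi_0,L_0)$ is $L=L_0\Lambda(L_0^2;V(\psi_0),V(\psi))$. Along it
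\begin{equation}\label{time}
K\Omega\,d\psi=L_0^{m-1}\,\Omega\,d\psi/F_L,\qquad\text{while}\qquad \omega=dF\wedge \Omega\,d\psi/F_L .
\end{equation}
Define the period
$$
\Pi(y;V_0)=\int_0^\pi K(y;V_0,V(\psi))\,\Omega(\psi)\,d\psi .
$$
It is real for real $y\ge0$ and real $V_0$, because the substitution $\psi\mapsto\pi-\psi$ conjugates the integrand.

The number $V_*=V(-i\gamma)$ is real. For $(u,L_0)\in N$, let $E(u,L_0)$ be the point of the level curve through $(-i\gamma,L_0)$ whose coordinate $\psi$ satisfies
\begin{equation}\label{E}
\int_{-i\gamma}^{\psi}K(L_0^2;V_*,V)\,\Omega\,d\psi=\frac u\pi\,\Pi(L_0^2;V_*).
\end{equation}
For $\delta=0$ and $\Omega=1$ we get $E(u,L_0)=(u-i\gamma,L_0)$. For nearby data, $E$ is well defined, is analytic in all variables, and commutes with $\iota$.

The function $F\circ E=L_0^m(L_0^2+V_*)$ is real. By (\ref{time}) and (\ref{E}), the form $E^*\omega$ is real for $L_0\ne0$, and hence everywhere. So Lemma \ref{metric} produces a metric with an integral of degree $n$ for every choice of $\gamma$ and $\Omega$. We now choose them so that there is a wall.

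\subsection{The equation of the wall}

Let $\ell=\ell(V_0)$ be the root near $1$ of $\ell^m(\ell^2+V_0)=2$. For real $\theta$ we put $V_0=V(\theta)$, and we look for an attached disc on which $F$ equals
\begin{equation}\label{Q}
Q_\theta(p)=(\ell p)^m(\ell^2p^2+V_0),\qquad p=\cos\phi .
\end{equation}
These are the values of $F$ at the points $(\theta,\ell\cos\phi)$. The disc will be obtained by sliding these points along the level curves of $F$. Put $y=\ell^2\cos^2\phi$ and, for real $\phi$,
$$
T(\phi)=\int_\theta^{-i\gamma}K(y;V_0,V(\psi))\,\Omega(\psi)\,d\psi .
$$
We shall see that the only obstruction is
\begin{equation}\label{Phi}
\Phi(\theta)=\int_0^\pi\Im T(\phi)\,d\phi+\int_0^\infty\Pi(\ell^2\cosh^2t;V_0)\,dt ,
\end{equation}
which is linear in $\Omega$.

\begin{lemma}\label{volterra}
There are $\gamma$ and $\Omega$, analytic in small $\delta$ and equal to $\gamma_0$ and $1$ at $\delta=0$, for which $\Phi\equiv0$.
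\end{lemma}
{\it Proof:} By (i), the kernels
$$
K_1(V_0,V)=\int_0^\pi K(\ell^2\cos^2\phi;V_0,V)\,d\phi,\qquad
K_2(V_0,V)=\int_0^\infty K(\ell^2\cosh^2t;V_0,V)\,dt
$$
are holomorphic near $(1,1)$. Since $K(y;1,1)=1/(ny+m)$, elementary integration gives
$$
K_1(1,1)=\frac{\pi}{n\sinh\gamma_0\cosh\gamma_0},\qquad
K_2(1,1)=\frac{\gamma_0}{n\sinh\gamma_0\cosh\gamma_0}.
$$
On the real axis $\Im\Omega=f$, where $f(\psi)=\sum h_j\sin2j\psi$. Let $\mathcal H$ be the Banach space of such series with the norm (\ref{norm}). Integrating from $\theta$ to $-i\gamma$ through $0$, we obtain
$$
\Phi(\theta)=-\int_0^\theta K_1(V(\theta),V(\psi))f(\psi)\,d\psi+\Phi_1(V(\theta)),
$$
$$
\Phi_1(V_0)=\int_0^\pi K_2(V_0,V(\psi))\,\Omega(\psi)\,d\psi-\int_0^\gamma K_1(V_0,V(-it))\,\Omega(-it)\,dt .
$$
Therefore
$$
\Phi'=-K_1(V,V)f+V'(\theta)\Big(\Phi_1'(V(\theta))-\int_0^\theta\partial_{V_0}K_1(V(\theta),V(\psi))f(\psi)\,d\psi\Big).
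$$

Expand the kernels in powers of $V(\theta)-1$ and $V(\psi)-1$. These functions have norm $O(\delta)$ in the Banach algebra of $\pi$-periodic Fourier series with weights $e^{4|j|}$. Taking the primitive is a bounded map from odd to even elements of this algebra. Hence $(f,\gamma,\delta)\mapsto(\Phi',\Phi(0))$ is an analytic map into $\mathcal H\times\mathbb R$. For $\delta=0$ it equals
$$
K_1(1,1)\Big(-f,\ \ \gamma_0-\int_0^\gamma\Omega(-it)\,dt\Big).
$$
This vanishes at $(f,\gamma)=(0,\gamma_0)$, and its differential there is triangular and invertible. The implicit function theorem applies.
\hfill $\Box$

\subsection{Discs along the wall}

From now on $\gamma$ and $\Omega$ are those of Lemma \ref{volterra}, and $E=E_\delta$.

\begin{lemma}\label{walldiscs}
For small $\delta$ there is a closed family of discs $D^\theta$ attached to $E_\delta$ on which $F=Q_\theta(\cos\phi)$. Their real loops are analytic in $(\phi,\theta,\delta)$ and equal $(\phi+\theta-\pi/2,\cos\phi)$ at $\delta=0$.
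\end{lemma}
{\it Proof:} The map $\xi=e^{2i\phi}$ sends the half-strip $S=\{0\le\Re\phi\le\pi,\ \Im\phi\ge0\}$ to the closed unit disc slit along $[0,1]$. We have $y=\ell^2(1+\xi)^2/(4\xi)$. For $\delta=0$, the only zero of $ny+m$ in $S$ is $\phi_c=\pi/2+i\gamma_0$. Fix small concentric closed discs $B'\subset B$ of different radii around its image $\xi_c=-e^{-2\gamma_0}$. By (i), for small $\delta$ the function $\Pi=\Pi(y;V_0)$ is holomorphic in $\xi$ off $B'$, and it vanishes at $\xi=0$.

\smallskip
{\it The sliding time.} We construct a holomorphic function $\tau$ on $S$ such that
\begin{equation}\label{tau}
\Im\tau=\Im T\ \text{ for real }\phi,\qquad \tau=\frac\phi\pi\Pi+\tau_1(\xi)\ \text{ off }B',
\end{equation}
where $\tau_1$ is single-valued and holomorphic off $B'$, and $\tau_1(0)=0$.

Take the Laurent expansion of $\phi\Pi/\pi$ in the annulus $B\setminus B'$, and let $\tau_-$ be its principal part. Let $\tau_+$ be holomorphic in the unit disc, with $\Im\tau_+=\Im T+\Im\tau_-$ on the circle and $\Re\tau_+(0)=\Re\tau_-(0)$. Put $\tau_1=\tau_+-\tau_-$. Then $\tau=\phi\Pi/\pi+\tau_1$ extends holomorphically over $B'$ and satisfies (\ref{tau}), and $\tau_1(0)$ is purely imaginary.

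Now integrate $\tau\,d\phi$ over the boundary of $S$. The values of $\tau$ on the two vertical sides differ by $\Pi$, and $\tau\to\tau_1(0)$ as $\Im\phi\to\infty$. The imaginary part of Cauchy's theorem gives $\pi\Im\tau_1(0)=\Phi(\theta)=0$, as required.

The conditions (\ref{tau}) determine $\tau$, and the construction is analytic in $(\theta,\delta)$. For $\delta=0$ the solution is
$$
\tau=\frac{\phi-\phi_c}{n\cos^2\phi+m}.
$$

\smallskip
{\it The disc off $B'$.} We define $\psi=\phi+\chi$ and $L=\ell\cos\phi\,\Lambda$ by
\begin{equation}\label{slide}
\int_\theta^{\phi+\chi}K(y;V_0,V)\,\Omega\,d\psi=\tau(\phi),\qquad \Lambda=\Lambda(y;V_0,V(\phi+\chi)).
\end{equation}
Both sides of the first equation increase by $\Pi$ when $\phi$ increases by $\pi$. So it is an equation in $\xi$ and $\chi$. For $\delta=0$, after multiplication by $ny+m$, it reads $\chi-\theta+\phi_c=0$.

We check that it stays holomorphic at $\xi=0$. Put $W=e^{2i\psi}$ and $W'=\delta/(yW)$, so that $V/y=(1+\delta W)/y+W'$. By (ii), $yK\Omega$ is a power series in $y^{-1},W,W'$, convergent for $|W|<e^4$ and small $y^{-1},W'$. Termwise integration in $\psi$ gives the primitive
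$$
\frac{y\Pi}{\pi}\,\psi+G(y^{-1},W,W'),
$$
where $G$ is holomorphic in the same polydisc. Multiplied by $y$, the first equation in (\ref{slide}) becomes
$$
\frac{y\Pi}\pi(\chi-\theta)+G\big|_{\psi=\phi+\chi}-G\big|_{\psi=\theta}=y\tau_1 .
$$
At $\psi=\phi+\chi$ we have $W=\xi e^{2i\chi}$ and $W'=4\delta e^{-2i\chi}/(\ell^2(1+\xi)^2)$. Since $\tau_1(0)=0$, all terms are holomorphic at $\xi=0$, and so is $\Lambda$.

The implicit function theorem now gives $\chi$ and $\Lambda$ as holomorphic functions of $\xi$ off $B'$, including $\xi=0$, for all small $\delta$.

\smallskip
{\it The disc over $B$.} Consider the system
$$
\dot\psi=\Omega^{-1}\Lambda^{m-1}(ny\Lambda^2+mV(\psi)),\qquad \dot\Lambda=-\Omega^{-1}\Lambda^mV'(\psi),
$$
which is holomorphic in $y$ and preserves $\Lambda^m(y\Lambda^2+V)$. Follow its trajectory from $(\psi,\Lambda)=(\theta,1)$ for the complex time $\tau(\phi)$. For $\delta=0$ this leads to $(\theta+\phi-\phi_c,1)$. So for small $\delta$ the endpoint is defined and holomorphic in $\xi\in B$. On $B\setminus B'$ it satisfies (\ref{slide}), and by uniqueness it agrees with the previous solution.

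Thus $\chi$ and $\zeta L=\ell(1+\xi)\Lambda/2$ are holomorphic functions of $\xi=\zeta^2$ in the unit disc. They define a disc $D^\theta$, on which $F=Q_\theta(\cos\phi)$.

\smallskip
{\it Attachment.} Let $\phi$ be real. The point $D^\theta(\phi)$ lies on the level curve through $(-i\gamma,L_0)$, where
\begin{equation}\label{L0}
L_0=\ell\cos\phi\;\Lambda(y;V_0,V_*)
\end{equation}
is real. By (\ref{time}), the integrands in (\ref{E}) and (\ref{slide}) differ by a factor that is constant along this curve. Hence $D^\theta(\phi)=E(u,L_0)$ with $u=\pi(\tau-T)/\Pi$. By (\ref{tau}), $u$ is real and increases by $\pi$ together with $\phi$. For $\delta=0$ we get $u=\phi+\theta-\pi/2$.

Finally, replacing $\theta$ by $\theta+2\pi$ leaves $\tau$ unchanged, because $\Pi$ is real, and adds $2\pi$ to $\chi$ and $u$. So the family is closed.
\hfill $\Box$

\medskip
\noindent{\it Proof of Theorem \ref{analytic}:} Apply Lemmas \ref{discs} and \ref{metric} to $E_\delta$, with $\nu\equiv-\gamma_0$. We get a metric (\ref{g}) on $|z|<2$ and an integral $I$ of its geodesic flow, both analytic in the point and in $\delta$. For $\delta=0$ the function $\mu$ is constant, so the metric is Euclidean.

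By local uniqueness, the discs $D^\theta$ are among those of Lemma \ref{discs}. Their points $z(\theta)$ trace an analytic deformation of the unit circle. For $\delta=0$, the value of $I$ on the direction tangent to the circle $|z|=r$ is $r^m(r^2+1)$. So $dI\ne0$ at $(z(\theta),a(\theta))$ for small $\delta$. Since $Q_\theta(1)=2$, Lemma \ref{wall} gives 1). To place the metrics on the unit disc, pull them back by the harmonic extension of $e^{i(\theta-\pi/2)}\mapsto z(\theta)$.

The polynomials (\ref{Q}) satisfy a) and b) of Lemma \ref{minimal}. Their non-zero critical values have modulus
$$
\frac2n\Big(\frac mn\Big)^{m/2}V(\theta)^{n/2},
$$
which is constant on no arc if $\delta\ne0$. So c) holds. For small $\delta$ all geodesics meet the wall, and 2) follows.

The coordinate $L_0$ on the real loops is constant along geodesics, because $I=L_0^m(L_0^2+V_*)$ is. Over the wall it is given by (\ref{L0}). It is therefore invariant under reflection, strictly increasing in $p$, and constant for $p=\pm1$. Its level curves give 3).
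\hfill $\Box$

\medskip
\noindent{\bf Remark.} By Corollary \ref{caustics}, the conclusion of the conjecture in \cite{GIT-21} fails even when the caustics come from a polynomial integral, whatever degree $n\ge3$ is prescribed.

\section{Smooth tables with a real hexagonal web}

Two of the three foliations used above are imaginary. We now start from a real web. Then $F$ has real critical points, and these produce islands. The equation of the wall becomes an Abel equation.

\begin{theorem}\label{smooth}
Every $C^2$-neighbourhood of the Euclidean metric on the closed unit disc contains a smooth metric whose billiard has a cubic integral $I$ with the following properties:\\
1) every polynomial integral of the billiard is a polynomial in $I$;\\
2) near the wall, the zero directions of $I$ form a hexagonal geodesic 3-web, one foliation of which is orthogonal to the wall, while the other two are exchanged by reflection;\\
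3) there is an orbit of period three whose points are surrounded by closed level curves of $I$ in the phase cylinder.
\end{theorem}

We take $\Omega=1$ and
$$
F=P(L)+\eta_1\cos3\psi+\eta_2\sin3\psi,\qquad P(L)=4L^3-3L,\qquad Y=F_L\partial_\psi-F_\psi\partial_L .
$$
Let $k$ be a smooth, real, $\iota$-invariant function on $N$ with $Yk=0$. Put
\begin{equation}\label{Ek}
E(x)=\exp(ik(x)Y)\,x .
\end{equation}
The complex flow of $Y$ is complete for $\eta=0$, so $E$ is defined for bounded $k$ and small $\eta$. It commutes with $\iota$. Moreover, $F\circ E=F$ and $E^*\omega=(1+iYk)\omega=\omega$ are real. For $\eta=0$ it has the form required in Lemma \ref{discs}, with $\nu=kP'$.

For $A$ near $4$, consider the polynomial $Ap^3+(1-A)p$, and let $-R$ be its minimum on $[0,1]$. At $A=4$ we have $R=1$ and $dR/dA=3/8$. So we may use $R$ as a parameter, and we denote the polynomial by $Q^R$. Note that $Q^1=P$.

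\subsection{Auxiliary discs}

We first produce the required discs one at a time, with a constant $k$ that varies from disc to disc.

\begin{lemma}\label{aux}
For small $\eta$ there is a disc with $a=0$, attached to (\ref{Ek}) with a constant $k=\lambda(\eta)$, on which $F=Q^{R(\eta)}(\cos\phi)$. It depends analytically on $\eta$ and equals $(\phi,\cos\phi)$ for $\eta=0$. Moreover,
$$
R=1+\eta_1+O(|\eta|^2),\qquad \lambda=f(R,|\eta|^2),
$$
where $f$ is analytic near $(1,0)$ and $f(1,0)=0$.
\end{lemma}
{\it Proof:} Apply Lemma \ref{discs} with $k\equiv\lambda$ and $\epsilon=(\lambda,\eta)$. Write $F(\phi)$ for the restriction of $F$ to the disc with parameters $(0,c)$. For $\eta=0$ it equals $P(\Re(c\zeta^{-1}))$, and $P'(1)\ne0$. Hence the equations $F(0)=1$, $F'(0)=0$ determine $c=c(\lambda,\eta)$, with $c(\lambda,0)=1$. The odd part of $F(\phi)$ is then a multiple of $\sin^3\phi$. It vanishes if and only if
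$$
d(\lambda,\eta):=F(\pi/3)-F(-\pi/3)=0 .
$$

The map $(\psi,L,\phi)\mapsto(-\bar\psi,\bar L,-\phi)$ takes the discs for $(\lambda,\eta_1,\eta_2)$ to those for $(\lambda,\eta_1,-\eta_2)$. So $d=\eta_2d_1$, where $d_1$ is analytic and even in $\eta_2$.

For $\eta=0$ we have $L=\cos\phi$ and $\chi=i\lambda(3+6\zeta^2)$. Hence $\psi(\pm\pi/3)=\pm(\pi/3-3\sqrt3\lambda)$. Since $P'(1/2)=0$,
\begin{equation}\label{first}
F(\pm\pi/3)=-1-\eta_1\cos(9\sqrt3\lambda)\pm\eta_2\sin(9\sqrt3\lambda)+O(|\eta|^2).
\end{equation}
Thus $d_1(\lambda,0)=2\sin(9\sqrt3\lambda)$. The equation $d_1=0$ defines $\lambda(\eta)$, with $\lambda(0)=0$. For this $\lambda$ we have $F(\phi)=Q^R(\cos\phi)$ for some $R$, and (\ref{first}) gives the expansion of $R$.

Both $\lambda$ and $R$ are even in $\eta_2$, so they are analytic functions of $\eta_1$ and $|\eta|^2$. Eliminating $\eta_1$ gives $f$.
\hfill $\Box$

\medskip
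Now fix $F=P(L)+\delta\cos3\psi$. Take the disc of Lemma \ref{aux} for $\eta=(\delta\cos3\theta,-\delta\sin3\theta)$ and add $\theta$ to its coordinate $\psi$. This gives a disc $\exp(i\lambda Y)C^\theta$ for our $F$, with a real loop $C^\theta$, where
\begin{equation}\label{R}
\lambda=f(R,\delta^2),\qquad R=R(\theta)=1+\delta\cos3\theta+O(\delta^2).
\end{equation}
The estimate of the remainder holds with all derivatives in $\theta$.

\subsection{The equation of the wall}

Let $\rho>0$ be small, and let $\kappa$ be a smooth function vanishing on $(-\infty,1-\rho^2]$. Put
$$
k=\kappa(-F)\ \text{ for } 0\le L\le\tfrac{\sqrt3}2,\qquad k=\kappa(F)\ \text{ for } -\tfrac{\sqrt3}2\le L\le0,
$$
and $k=0$ elsewhere. Since $|F|\le|\delta|$ on the boundaries of these strips, $k$ is smooth. It is $\iota$-invariant, and $Yk=0$.

The mean of $k$ over $C^\theta$ is
\begin{equation}\label{mean}
\frac2\pi\int_{\pi/6}^{\pi/2}\kappa\big(-Q^R(\cos\phi)\big)\,d\phi=\int_{1-\rho^2}^R\frac{w(R,t)\,\kappa(t)}{\sqrt{R-t}}\,dt .
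\end{equation}
Here $w$ is analytic and positive near $(1,1)$, as one sees by using $\pm\sqrt{R+Q^R(\cos\phi)}$ as a coordinate near the minimum. We want this mean to equal $\lambda$.

Put $R=1+\rho^2x$, $t=1+\rho^2x'$ and $\kappa(t)=\rho\,U(x')$. Fix a smooth function $\vartheta$ that vanishes near $x=-1$ and equals $1$ for $x\ge-1/2$. We solve
\begin{equation}\label{abel}
\int_{-1}^x\frac{w\,U(x')}{\sqrt{x-x'}}\,dx'=\rho^{-2}\vartheta(x)f(1+\rho^2x,\delta^2),\qquad |x|\le1 .
\end{equation}
Multiply by $(x''-x)^{-1/2}$, integrate over $[-1,x'']$ and differentiate in $x''$. This classical transformation turns (\ref{abel}) into an equivalent Volterra equation of the second kind with a smooth kernel. So there is a unique solution $U$. It is smooth in $(x',\delta)$ and vanishes near $x'=-1$.

We always take $|\delta|\ll\rho^2$. Then $k$ involves only the values of $\kappa$ just constructed, and its mean over every $C^\theta$ equals $\lambda$. Let $E_\delta$ be the map (\ref{Ek}) for this $k$.

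Let us estimate the metric at $\delta=0$. Since $f(1,0)=0$, the right-hand side of (\ref{abel}) and its derivatives are bounded uniformly in $\rho$. So are $U$, $U'$ and $U''$, whence $\kappa^{(j)}=O(\rho^{1-2j})$ for $j\le2$.

As $1+P(L)=(L+1)(2L-1)^2$, the function $\nu=kP'$ is supported where $|2|L|-1|\le\rho$. On this set $P'=O(\rho)$. Hence $\nu$ is bounded in $C^2$ uniformly in $\rho$. By (\ref{base}),
$$
\mu(z)=\frac1{2\pi}\int_0^{2\pi}\nu\big(\Re(ze^{-i\phi})\big)\,d\phi .
$$
For $|z|\le2$, the integrand is supported on a set of measure $O(\sqrt\rho)$. Therefore
\begin{equation}\label{small}
\|\mu\|_{C^2}=O(\sqrt\rho).
\end{equation}

\noindent{\it Proof of Theorem \ref{smooth}:} Fix a small $\rho$, and then take $\delta\ne0$ small. By (\ref{small}), Lemmas \ref{discs} and \ref{metric} give a smooth metric with a cubic integral $I$ of its geodesic flow.

The function $k(C^\theta(\phi))-\lambda$ is smooth and $\pi$-periodic, and has mean zero. So it is the imaginary part of $\tau=\zeta^2\tilde\tau$, where $\tilde\tau$ is even, holomorphic, and smooth up to the boundary and in $(\theta,\delta)$. Define
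$$
D^\theta=\exp(\tau Y)\exp(i\lambda Y)\,C^\theta .
$$
In the variables $\chi$ and $l=\zeta L$, this is the result of following the system
$$
\dot\chi=\tilde\tau\,(12l^2-3\zeta^2),\qquad \dot l=\frac{3\delta}{2i}\,\tilde\tau\,\big(\zeta^6e^{3i\chi}-e^{-3i\chi}\big)
$$
for unit time. The system is holomorphic and even in $\zeta$. For $\delta=0$ its solutions exist for all time, so for small $\delta$ they exist up to time $1$. Hence $D^\theta$ is a disc.

On the unit circle, since $Yk=0$,
$$
D^\theta=\exp(ikY)\exp(\Re\tau\,Y)\,C^\theta=E_\delta\big(\exp(\Re\tau\,Y)\,C^\theta\big).
$$
So $D^\theta$ is attached to $E_\delta$. The flow preserves $F$, whence $F=Q^{R(\theta)}(\cos\phi)$ on $D^\theta$.

For $\delta=0$ this disc has $L=\cos\phi$ and is one of the discs (\ref{base}). Its parameters are $c=1$ and $a=\theta$, since $\tilde\tau(0)$ is then imaginary. By local uniqueness, for small $\delta$ the discs $D^\theta$ are among those of Lemma \ref{discs}, and their points trace a smooth deformation of the unit circle.

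In the coordinate $ze^{-\mu}$, the metric is conformal with the factor $e^{2\mu}$, and the curve tends smoothly to the circle of radius $e^{-\mu(1)}$ as $\delta\to0$. By (\ref{small}), the domain inside the curve is isometric to the unit disc with a metric as $C^2$-close to the Euclidean one as we wish. In particular, the curve is strictly convex and all geodesics meet it. Also $Q^R(1)=1$, and $dI\ne0$ in the tangent direction because $P'(1)\ne0$. By Lemma \ref{wall}, $I$ is an integral of the billiard.

The critical values of its wall polynomials are $\pm R(\theta)$. By (\ref{R}), the function $R(\theta)$ has exactly three maxima and three minima, all non-degenerate, and no other critical points. So Lemma \ref{minimal} applies and gives 1).

The polynomial $Q^R$ has three simple roots, one equal to $0$ and two near $\pm\sqrt3/2$. Hence $I$ has three distinct real zero directions near the wall, with the stated symmetry. By \cite{Ag-19}, the zero directions of such a cubic integral form a hexagonal geodesic 3-web. This proves 2).

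Inside the phase cylinder, the function $Q^{R(\theta)}(p)$ has exactly three local minima. They are non-degenerate and lie near $p=1/2$, over the maxima of $R$. The billiard map permutes them. Being close to the billiard map of the round disc, it shifts $\theta$ there by about $2\pi/3$. So the permutation is cyclic, which proves 3).
\hfill $\Box$

\section{Concluding remarks}

\noindent$\bullet$ {\it Billiards with a potential}

\smallskip
Our metrics have the form $e^{2\mu}|dw|^2$ on a plane domain. By the Maupertuis principle, Theorem \ref{analytic} gives analytic convex plane billiards with the almost constant potential $-e^{2\mu}/2$ whose least degree of a non-constant polynomial integral, on the zero energy level, is any prescribed $n\ge3$.

\medskip
\noindent$\bullet$ {\it Real webs on analytic discs}

\smallskip
The cut-off in (\ref{abel}) makes the construction of Theorem \ref{smooth} non-analytic. We have not decided whether an analytic, almost flat disc can have an integrable billiard with a chain of three islands.

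\medskip
\noindent$\bullet$ {\it Classification}

\smallskip
Both constructions are perturbative, and we do not claim that they give all polynomially integrable tables. In both, only one pair of critical values of the wall polynomial moves. It would be interesting to know which families of wall polynomials can occur when several pairs move at once.

\end{document}
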